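# An Aggregate Flexibility Model of Optimal Size: Sparsifying Minkowski Sums Without Symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** The flexibility of a fleet of electric vehicles and batteries over $T$ periods is a Minkowski sum of convex sets, whose exact description can be exponentially large. Many compact inner approximations are in use, but it has been unclear whether any can guarantee a prescribed accuracy for every fleet. We show that one can. Any sum of compact convex sets in $\mathbb R^T$ contains a translate of a reweighted sum of at most $\lceil 32T/\varepsilon^2\rceil$ of its summands, which in turn contains a translate of the whole sum scaled by $1-\varepsilon$. No symmetry is required, and the size is optimal up to a constant. The proof is a barrier argument on volumes of Minkowski differences. We also give a sampling algorithm that attains the same guarantee about an explicit center, at a polylogarithmic cost in size. As a further consequence, every sum of submodular functions has a linear-size sparsifier once a modular term is allowed.

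**Index Terms:** aggregate flexibility, Minkowski sum, inner approximation, sparsification, mixed volume.

## Nomenclature

*A. Indices, Sets, and Functions*

| Symbol | Meaning |
|---|---|
| $i,\ \mathcal I$ | Index and finite set of devices |
| $F_i,\ F,\ \hat F$ | Flexibility set of device $i$, their sum, and the reduced model |
| $h_K(x)$ | Support function $\max_{p\in K}\langle p,x\rangle$ |
| $\omega_K(x)$ | Width $h_K(x)+h_K(-x)$ |
| $R\ominus L$ | Minkowski difference $\{p: p+L\subseteq R\}$ |
| $\sigma(R,L)$ | Volume share of $L$ relative to $R$ |

*B. Parameters*

| Symbol | Meaning |
|---|---|
| $T,\ n$ | Number of periods, and dimension of $F$ ($n\le T$) |
| $\varepsilon$ | Accuracy, in $(0,1)$ |
| $C,\ c_0$ | Positive universal constants; $C$ may change between lines |

*C. Decision Variables*

| Symbol | Meaning |
|---|---|
| $w_i$ | Weight of device $i$ in the reduced model |
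| $b,\ c$ | Offset and center of the reduced model |

## I. Introduction

Electric vehicles (EVs), home batteries, and thermostatic loads can shift a large amount of demand in time. Since a system operator cannot dispatch each of them, an aggregator reports the total power profiles that its fleet can deliver. The report should be short, every profile in it should be deliverable, and little flexibility should be left out. These goals conflict. The deliverable profiles form the Minkowski sum of the device sets, and computing such sums is hard in general [1]. For lossless storage the sum has an exact description, but with exponentially many inequalities in the number of periods [2].

Most studies therefore seek an inner approximation. A single virtual battery was proposed in [3] and optimized over homothets in [4]. Zonotopes were used in [5], unions of homothets in [6], affine images of a base set in [7], and selected vertices in [8]. Reference [9] observed that one battery cannot reflect very different device shapes, and introduced a model made of several virtual batteries. These methods ensure deliverability. To our knowledge, none has both a size that is polynomial in the horizon and independent of the fleet, and a worst-case bound on the lost flexibility. In particular, the number of batteries that the model of [9] needs for a given accuracy has been unknown.

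A separate literature in convex geometry and algorithms replaces a long sum by a few reweighted terms. Sums of segments in $\mathbb R^T$ need only $O(T\log T/\varepsilon^2)$ terms [10]. Reis and Rothvoss [11] improved this to $O(T\log(1/\varepsilon)/\varepsilon^2)$. Sums of quadratic forms need $O(T/\varepsilon^2)$ terms [12]. Jambulapati, Lee, Liu, and Sidford [13] obtained a nearly linear bound for sums of norms, which correspond to centrally symmetric sets. All these results assume symmetry, which already fails for an EV with a fixed energy demand. Without symmetry, the usual notion of a sparsifier requires order $T^2$ terms even for directed graphs, and reference [14] gives $O(T^3/\varepsilon^2)$ terms for general submodular hypergraphs.

This paper removes the symmetry assumption by letting the approximation choose its own center. We make three contributions.

1) **Reduced Model for Arbitrary Convex Devices.** Every fleet has an inner approximation built from $O(T/\varepsilon^2)$ of its devices that retains a $(1-\varepsilon)$-scaled copy of the true set. The bound does not depend on the number or the shapes of the devices.

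2) **Optimality of the Size.** This many devices can be necessary, even for EVs with two charging periods each. Order $T$ virtual batteries remain necessary when they may be designed freely. For fixed accuracy, the multi-battery model therefore needs $\Theta(T)$ batteries.

3) **Sampling Algorithm with an Explicit Center.** A nearly linear number of devices suffices when they are drawn at random, with probabilities computed from support functions and log-concave samples.

Section II defines the model, and Section III explains the difficulties caused by asymmetry. Section IV gives the construction of optimal size, and Section V gives the sampling algorithm. Extensions, a comparison, and conclusions follow in Sections VI–VIII. The main statements are located as follows:

1) The upper bound is Theorem 1, and its effect on operating cost is Proposition 1.

2) The lower bounds are Propositions 2 and 3.

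3) The sampling guarantee is Theorem 2, and Corollary 1 specializes it to the Santaló point.

## II. Reduced Flexibility Model

### A. Problem description

Device $i\in\mathcal I$ can follow any power profile in a nonempty compact convex set $F_i\subset\mathbb R^T$. The fleet can deliver exactly the profiles in
$$F=\sum_{i\in\mathcal I}F_i=\Big\{\sum_i p_i:\ p_i\in F_i\Big\}.$$
The main example is a *battery*, meaning a nonempty set of the form
$$\Big\{p:\ \underline p_t\le p_t\le\overline p_t,\quad \underline E_t\le\sum_{s\le t}p_s\le\overline E_t,\quad t=1,\dots,T\Big\}.\tag{1}$$
This form includes EVs with time-varying availability. Our upper bounds do not use it.

We want a report that is: 1) *Compact*. Its size does not grow with the fleet. 2) *Deliverable*. It is contained in $F$. 3) *Accurate*. It loses a small fraction of $F$ in every direction.

### B. Reduced model and its accuracy

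A *reduced model* is a set
$$\hat F=b+\sum_{i\in\mathcal I}w_iF_i,\qquad b\in\mathbb R^T,\quad w_i\ge0 .\tag{2}$$
Its *size* is the number of nonzero weights. Translates and positive multiples of batteries are batteries, so for a fleet of batteries (2) is a multi-battery model.

**Definition 1.** (Accuracy) A set $\hat F$ is *$\varepsilon$-accurate with center* $c\in F$ if
$$c+(1-\varepsilon)(F-c)\ \subseteq\ \hat F\ \subseteq\ F.\tag{3}$$

**Remark on disaggregation.** The selected devices serve as templates, and their weights may exceed one. A profile in $\hat F$ is delivered by the whole fleet, which the second inclusion in (3) makes possible.

## III. Difficulties Caused by Asymmetry

### A. Two special cases

If all $F_i$ are homothetic, one device reproduces $F$ exactly. If every $F_i$ is centrally symmetric, we can translate it so that $h_{F_i}$ is a seminorm. Then (3) amounts to approximating a sum of seminorms, and [13] applies. The next two examples show why general fleets do not reduce to these cases. Throughout, $H=\lfloor T/2\rfloor$, and $e_t$ is the $t$-th unit vector.

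### B. Examples illustrating the effect of asymmetry

**Example 1** (the center cannot be arbitrary). For each $j\le H<k\le 2H$, take a load that may move one unit from period $k$ to period $j$, so that $F_{jk}=[0,e_j-e_k]$. Suppose that (3) holds with $c=0$.

The function $\sum_{t\le H}p_t$ has the unique minimizer $0$ on $F$ and the unique minimizer $b$ on $\hat F$. Since $0\in\hat F\subseteq F$, we get $b=0$. The point $(1-\varepsilon)(e_j-e_k)$ lies in $\hat F$. The generators cannot cancel one another, so $w_{jk}>0$. Thus all $H^2$ devices are needed, for every $\varepsilon<1$.

**Example 2** (matching widths is not enough). Let $T\ge3$ and $\Delta=\operatorname{conv}\{e_1,\dots,e_T\}$. Take $F_1=\Delta$ and $F_2=-\Delta/(T-1)$. The set $G=TF_2$ has the same width as $F=F_1+F_2$ in every direction, so it is a perfect model of the symmetrized fleet.

Now add the support functions over the directions $-e_1,\dots,-e_T,\ \sum_te_t$. These directions sum to zero, so the result is invariant under translation. It equals $2$ for $F$ and $T$ for $G$. Hence a translate of $\theta G$ is deliverable only if $\theta\le2/T$.

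A general construction must therefore use the asymmetric shapes themselves, and it needs some freedom in the center.

## IV. A Reduced Model of Optimal Size

We translate the devices so that $0\in F_i$, and work in the span of $F$, identified with $\mathbb R^n$. This changes only $b$ and $c$. The case $n=0$ is trivial. Volume $|\cdot|$ in $\mathbb R^n$ is scaled so that $|F|=1$. A *body* is a compact convex set of positive volume.

### A. Volume shares

For a body $R$ and a nonempty compact convex set $L$, define
$$\sigma(R,L)=\frac{d}{dt}\log|R+tL|\,\Big|_{t=0^+}.$$

**Lemma 1.** The share $\sigma(R,L)$ is nonnegative, and $\sum_i\sigma(R,F_i)=\sigma(R,F)$. For all $t\ge0$,
$$|R+tL|\ge|R|\,\big(1+t\sigma(R,L)\big),\qquad |R\ominus tL|\ge|R|\,\big(1-t\sigma(R,L)\big).\tag{4}$$

These facts are classical [15], [16], and Appendix A gives a proof. The same number governs both adding $L$ and making room for $L$. It is also invariant under translations of $L$, so no center has to be fixed in advance.

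**Remark on interpretation.** If every $F_i$ is a box and $n=T$, then $\sigma(F,F_i)$ is the share of device $i$ in the fleet's power range, summed over periods. In general these shares add up to $\sigma(F,F)=n$.

### B. Selection of devices

Algorithm 1 grows a sum $A=\sum_iw_iF_i$ between two moving multiples of $F$. It maintains bodies $P,Q$ and real numbers $u,l$ such that
$$h_P+h_A\le u\,h_F,\qquad h_Q+l\,h_F\le h_A .\tag{5}$$
Thus $P$ consists of translations that place $A$ inside $uF$. Once $l>0$, the body $Q$ consists of translations that place $lF$ inside $A$.

> **Algorithm 1: Barrier Selection**
>
> **Input:** the sets $F_i$ and the accuracy $\varepsilon$.
>
> **Initialization:** $\eta=\varepsilon/4$, $\ N=\lceil32n/\varepsilon^2\rceil$, $\ A=\{0\}$, $\ P=Q=nF$, $\ u=n$, $\ l=-n$.
>
> **Repeat $N$ times:**
> 1. *Outer update.* Choose $\delta\ge0$ maximizing $e^{-\delta}|P+\delta F|$. Set $P\leftarrow P+\delta F$ and $u\leftarrow u+\delta$.
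> 2. *Inner update.* Choose $\delta\ge0$ maximizing $e^{\delta}|Q\ominus\delta F|$. Set $Q\leftarrow Q\ominus\delta F$ and $l\leftarrow l+\delta$.
> 3. *Device update.* Choose $i$ with $\sigma(Q,F_i)>0$ and $\sigma(P,F_i)\le\sigma(Q,F_i)$. With $t=\eta/\sigma(Q,F_i)$, set
> $$A\leftarrow A+tF_i,\qquad P\leftarrow P\ominus tF_i,\qquad Q\leftarrow Q+tF_i .$$
>
> **Output:** $\hat F=(a+A)/u$ for any $a\in P$.

**Theorem 1.** For all nonempty compact convex sets $F_i\subset\mathbb R^T$ and every $\varepsilon\in(0,1)$, Algorithm 1 is well defined. It returns an $\varepsilon$-accurate reduced model of size at most $\lceil32n/\varepsilon^2\rceil$.

Appendix B proves Theorem 1. The first two updates balance the total shares of $P$ and $Q$, so that some device helps the inner inclusion at least as much as it hurts the outer one. The Brunn–Minkowski inequality then keeps the final gap $u-l$ of order $n$, while $u$ grows to order $n/\varepsilon$.

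**Remark on the origin of the technique.** Selecting one term at a time against two barriers is the method of Batson, Spielman, and Srivastava [12]. Letting the barrier positions adjust themselves follows the viewpoint of [17]. To our knowledge, measuring slack by the volume of a Minkowski difference is due to Reis and Rothvoss [11], who did so for segments. We claim no novelty for centrally symmetric summands. The contribution of Theorem 1 is that it holds for arbitrary convex sets.

### C. Guarantee on operating cost

**Proposition 1.** If $\hat F$ is $\varepsilon$-accurate with center $c$, then every continuous convex function $J$ on $F$ satisfies
$$0\le\min_{\hat F}J-\min_FJ\le\varepsilon\Big(J(c)-\min_FJ\Big).$$

Indeed, $\hat F\subseteq F$ gives the first inequality. If $p^*$ minimizes $J$ on $F$, then $(1-\varepsilon)p^*+\varepsilon c\in\hat F$, and convexity gives the second. One report thus serves energy cost minimization, peak shaving, and tracking alike. For a fleet of batteries it consists of $O(T^2/\varepsilon^2)$ inequalities.

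### D. Optimality of the size

**Proposition 2.** Let $H^{-1/2}\le\varepsilon\le1/2$. There is a fleet of EVs for which every $\varepsilon$-accurate reduced model has size at least $H/(18\varepsilon^2)$.

**Proposition 3.** There is a fleet of EVs for which every $\varepsilon$-accurate sum of batteries, for any $\varepsilon<1$, has at least $H$ summands. The batteries need not belong to the fleet.

Both are proved in Appendix C. Proposition 2 is a version of the known lower bound for cut sparsifiers [18], and shows that Theorem 1 is optimal up to a constant in the stated range. Proposition 3 shows that designing the virtual batteries cannot improve the dependence on $T$.

## V. Sampling Algorithm with an Explicit Center

Algorithm 1 uses volumes of Minkowski differences, and we do not claim that it runs in polynomial time. Its center is also known only at the end. We now give an alternative in which the center is an input.

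Fix $c$ in the interior of $F\subset\mathbb R^n$, and write $c=\sum_ic_i$ with $c_i\in F_i$. Devices that consist of one point can be discarded. Let $X$ be a random price vector in $\mathbb R^n$ with density proportional to $\exp(-h_{F-c}(x))$. Define
$$\tau_i=\mathbb E\,\omega_{F_i}(X),\qquad\Lambda(c)=\sum_i\tau_i .$$
The score $\tau_i$ is the expected gap between the largest and smallest bill of device $i$.

> **Algorithm 2: Importance Sampling**
>
> **Input:** estimates $\hat\tau_i\ge\tau_i$ with sum $\hat\Lambda$, the accuracy $\varepsilon$, and a sample size $N$.
>
> Draw $i_1,\dots,i_N$ independently with probabilities $\pi_i=\hat\tau_i/\hat\Lambda$.
>
> **Output:**
> $$\hat F=c+\frac1{(1+\varepsilon/2)N}\sum_{j=1}^N\frac{F_{i_j}-c_{i_j}}{\pi_{i_j}} .$$

**Theorem 2.** Let $\rho\in(0,1)$ and
$$N\ge C\,\hat\Lambda\,\varepsilon^{-2}\big(\log^3(2\hat\Lambda/\varepsilon)+\log(1/\rho)\big).$$
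With probability at least $1-\rho$, the output of Algorithm 2 is $\varepsilon$-accurate with center $c$.

The proof, in Appendix D, adapts the sampling and chaining argument of [13] to asymmetric sets. It remains to find a center with small $\Lambda(c)$. The *Santaló point* $c^*$ of $F$ is the minimizer of the convex function
$$c\mapsto\log\int e^{-h_F(x)+\langle c,x\rangle}\,dx .$$

**Corollary 1.** There is a universal constant $\alpha$ such that $\Lambda(c^*)\le Cn\log^{\alpha}(n+1)$. Hence every fleet has an $\varepsilon$-accurate reduced model with center $c^*$ and size $n\varepsilon^{-2}\operatorname{polylog}(2n/\varepsilon)$.

Corollary 1 is proved in Appendix E, using a theorem of Bizeul and Klartag [19].

**Remark on implementation.** For batteries, each value of a support function is a linear program. The density of $X$ is log-concave, so polynomial-time samplers apply [20]. The scores are averages over such samples, and the gradient of the function defining $c^*$ is $\mathbb EX$. We do not analyze numerical precision here.

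## VI. Possible Extensions

1) **Device costs.** Suppose device $i$ has a continuous convex cost $f_i$ on $F_i$, with maximum $\bar f_i$. Apply Theorem 1 in $\mathbb R^{T+1}$ to the sets $\{(p,y):p\in F_i,\ f_i(p)\le y\le\bar f_i\}$. Let $f(p)$ be the least cost at which the fleet delivers $p$, and let $\hat f(p)$ be the least cost in the reduced model. Then $\hat f\ge f$. If $c$ denotes the power part of the center, (3) gives
$$\hat f\big((1-\varepsilon)p+\varepsilon c\big)\le(1-\varepsilon)f(p)+\varepsilon\sum_i\bar f_i\qquad(p\in F).$$

2) **Network constraints.** For a fleet spread over $B$ buses, stack the nodal profiles in $\mathbb R^{BT}$. Intersecting both $F$ and $\hat F$ with a convex set of network-feasible injections preserves (3), provided that $c$ is network-feasible. Theorem 2 allows any such interior center.

3) **Submodular functions and directed hypergraphs.** Let $f=\sum_if_i$, where each $f_i$ is submodular on a $T$-element set and $f_i(\emptyset)=0$. The base polytope of $f_i$ has support value $f_i(S)$ at the indicator vector of $S$ [21]. Applying Theorem 1 to these polytopes gives $O(T/\varepsilon^2)$ nonzero weights and modular functions $b$ and $c$, with $c$ in the base polytope of $f$, such that
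$$(1-\varepsilon)\big(f(S)-c(S)\big)\le\sum_iw_if_i(S)+b(S)-c(S)\le f(S)-c(S)\quad\text{for all }S.$$
This covers the cut functions of directed graphs and hypergraphs. If one insists on $b=c=0$, the complete directed bipartite graph needs all its $H^2$ arcs, because each arc is the only arc of some cut.

## VII. Comparison with Previous Work

Table I compares the sizes guaranteed by the closest results. The methods of [3]–[9] are omitted because they have no comparable worst-case guarantee.

**Table I. Guaranteed number of terms**

| Result | Summands | Size |
|---|---|---|
| [10] | Segments | $O(T\log T/\varepsilon^2)$ |
| [11] | Segments | $O(T\log(1/\varepsilon)/\varepsilon^2)$ |
| [13] | Centrally symmetric sets | $T\varepsilon^{-2}\operatorname{polylog}(T/\varepsilon)$ |
| [14] | Nonnegative submodular functions, with $b=c=0$ | $O(T^3/\varepsilon^2)$ |
| Theorem 1 | Arbitrary compact convex sets | $\lceil32T/\varepsilon^2\rceil$ |
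| Corollary 1 | Arbitrary compact convex sets, with $c=c^*$ | $T\varepsilon^{-2}\operatorname{polylog}(T/\varepsilon)$ |

The row for [14] has a prescribed center and is therefore a different guarantee. Example 1 shows that this difference alone rules out linear size. Our bounds concern the worst case, their constants are not optimized, and we report no numerical experiments.

## VIII. Conclusion

A sum of arbitrary convex flexibility sets has a $(1-\varepsilon)$ inner approximation with $O(T/\varepsilon^2)$ reweighted summands, and this size is optimal. The symmetry assumed in earlier sparsification results is unnecessary once the center may be chosen. Sampling achieves nearly the same size about the Santaló point. Two questions remain open: whether the optimal size can be reached in polynomial time, and whether it can be reached with the Santaló point as center.

## References

[1] H. R. Tiwary, "On the hardness of computing intersection, union and Minkowski sum of polytopes," *Discrete Comput. Geom.*, 2008.

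[2] K. Mukhi, G. Loho, and A. Abate, "Exact characterization of aggregate flexibility via generalized polymatroids," preprint, 2025.

[3] H. Hao, B. M. Sanandaji, K. Poolla, and T. L. Vincent, "Aggregate flexibility of thermostatically controlled loads," *IEEE Trans. Power Syst.*, 2015.

[4] L. Zhao, W. Zhang, H. Hao, and K. Kalsi, "A geometric approach to aggregate flexibility modeling of thermostatically controlled loads," *IEEE Trans. Power Syst.*, 2017.

[5] F. L. Müller, J. Szabó, O. Sundström, and J. Lygeros, "Aggregation and disaggregation of energetic flexibility from distributed energy resources," *IEEE Trans. Smart Grid*, 2019.

[6] M. S. Nazir, I. A. Hiskens, A. Bernstein, and E. Dall'Anese, "Inner approximation of Minkowski sums: A union-based approach and applications to aggregated energy resources," arXiv:1810.01587.

[7] F. Al Taha, T. Vincent, and E. Bitar, "An efficient method for quantifying the aggregate flexibility of plug-in electric vehicle populations," arXiv:2207.07067.

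[8] E. Öztürk, T. Faulwasser, K. Worthmann, M. Preißinger, and K. Rheinberger, "Alleviating the curse of dimensionality in Minkowski sum approximations of storage flexibility," arXiv:2311.01614.

[9] F. Al Taha, T. Vincent, and E. Bitar, "A multi-battery model for the aggregate flexibility of heterogeneous electric vehicles," arXiv:2304.06769.

[10] M. Talagrand, "Embedding subspaces of $L_1$ into $\ell_1^N$," *Proc. Amer. Math. Soc.*, 1990.

[11] V. Reis and T. Rothvoss, "Linear-size $\ell_1$ sparsifiers," preprint, 2026.

[12] J. Batson, D. A. Spielman, and N. Srivastava, "Twice-Ramanujan sparsifiers," *SIAM J. Comput.*, 2012.

[13] A. Jambulapati, J. R. Lee, Y. P. Liu, and A. Sidford, "Sparsifying sums of norms," in *Proc. FOCS*, 2023.

[14] Y. Kenneth and R. Krauthgamer, "Cut sparsification and succinct representation of submodular hypergraphs," in *Proc. ICALP*, 2024.

[15] R. Schneider, *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed. Cambridge Univ. Press, 2014.

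[16] G. Matheron, "La formule de Steiner pour les érosions," *J. Appl. Probab.*, 1978.

[17] Z. Allen-Zhu, Z. Liao, and L. Orecchia, "Spectral sparsification and regret minimization beyond matrix multiplicative updates," in *Proc. STOC*, 2015.

[18] A. Andoni, J. Chen, R. Krauthgamer, B. Qin, D. P. Woodruff, and Q. Zhang, "On sketching quadratic forms," in *Proc. ITCS*, 2016.

[19] P. Bizeul and B. Klartag, "Distances between non-symmetric convex bodies: optimal bounds up to polylog factors," preprint, 2025.

[20] L. Lovász and S. Vempala, "The geometry of logconcave functions and sampling algorithms," *Random Struct. Algorithms*, 2007.

[21] S. Fujishige, *Submodular Functions and Optimization*, 2nd ed. Elsevier, 2005.

[22] C. Borell, "Convex measures on locally convex spaces," *Ark. Mat.*, 1974.

[23] S. Boucheron, G. Lugosi, and P. Massart, *Concentration Inequalities*. Oxford Univ. Press, 2013.

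## Appendix A: Proof of Lemma 1

We use standard facts on mixed volumes [15, Sec. 5.1]. The function $t\mapsto|R+tL|$, $t\ge0$, is a polynomial with nonnegative coefficients. Its linear coefficient $D(R,L)=|R|\,\sigma(R,L)$ is continuous in $R$, Minkowski additive in $L$, and invariant under translations. If $R$ is a polytope with facets $R_j$ and outer unit normals $a_j$, then
$$D(R,L)=\sum_j\operatorname{vol}_{n-1}(R_j)\,h_L(a_j).$$
These facts give everything except the second inequality in (4).

For that inequality, translate $L$ so that $0\in L$. Then $h_L\ge0$ and $R\ominus tL\subseteq R$. First suppose that $R=\{p:\langle a_j,p\rangle\le\beta_j\ \forall j\}$ is a polytope. Choose $y_j\in L$ with $\langle a_j,y_j\rangle=h_L(a_j)$.

Let $p\in R\setminus(R\ominus tL)$, and put
$$s=\min_{j:\,h_L(a_j)>0}\frac{\beta_j-\langle a_j,p\rangle}{h_L(a_j)} .$$
Then $0\le s<t$ and $p+sL\subseteq R$. For a minimizing index $j$, the point $p+sy_j$ lies in $R_j$. Hence $p$ belongs to the prism $R_j-[0,t]y_j$, whose volume is $t\operatorname{vol}_{n-1}(R_j)h_L(a_j)$. Summing over $j$ gives
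$$|R|-|R\ominus tL|\le tD(R,L).$$

For a general body $R$, take polytopes $R'\subseteq R$ converging to $R$. Then $|R\ominus tL|\ge|R'\ominus tL|\ge|R'|-tD(R',L)$, and we pass to the limit. ∎

## Appendix B: Proof of Theorem 1

Define the potentials
$$\Psi^+=u-\log|P|,\qquad\Psi^-=l+\log|Q| .$$
Initially (5) holds with equality, and $\Psi^+=-\Psi^-=n-n\log n$. Each update preserves (5), because support functions add under Minkowski sums and $h_{R\ominus L}+h_L\le h_R$ whenever $R\ominus L$ is nonempty.

*Part 1: Outer update.* The function $e^{-\delta}|P+\delta F|$ is continuous and tends to zero, so it has a maximizer. Comparison with $\delta=0$ shows that $\Psi^+$ does not increase. The right derivative at the maximizer is nonpositive, so the updated body satisfies
$$\sigma(P,F)\le1.\tag{B.1}$$

*Part 2: Inner update.* Since $0\in F$, the sets $Q\ominus\delta F$ decrease in $\delta$, and they are empty for large $\delta$. Since $Q$ is closed, each one with $\delta>0$ is the intersection of those before it. Their volume is therefore upper semicontinuous in $\delta$, and $e^\delta|Q\ominus\delta F|$ has a maximizer. Comparison with $\delta=0$ shows that the updated $Q$ is a body and that $\Psi^-$ does not decrease.

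Convexity of $F$ gives $(Q\ominus\delta F)\ominus tF=Q\ominus(\delta+t)F$. Hence the updated body satisfies $e^t|Q\ominus tF|\le|Q|$ for all $t>0$. By (4), $e^t(1-t\sigma(Q,F))\le1$. Letting $t\to0$ gives
$$\sigma(Q,F)\ge1.\tag{B.2}$$

*Part 3: Device update.* By Lemma 1, (B.1), and (B.2),
$$\sum_i\sigma(P,F_i)\le1\le\sum_i\sigma(Q,F_i).$$
All terms are nonnegative, so some $i$ has $\sigma(Q,F_i)>0$ and $\sigma(P,F_i)\le\sigma(Q,F_i)$. The chosen step satisfies $t\sigma(P,F_i)\le t\sigma(Q,F_i)=\eta<1$. By (4), $P$ remains a body, and
$$\Psi^+\text{ rises by at most }-\log(1-\eta),\qquad\Psi^-\text{ rises by at least }\log(1+\eta).$$

*Part 4: The final gap.* After $N$ rounds, write $|P|=(nx)^n$, $|Q|=(ny)^n$, and $g=u-l=2nz$. Parts 1–3 give
$$u\le n-N\log(1-\eta)+n\log x,\qquad l\ge-n+N\log(1+\eta)-n\log y.\tag{B.3}$$
Adding the two inequalities in (5) gives $h_P+h_Q\le gh_F$. The widths of $P$ and $Q$ are positive, so $g>0$ and
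$$P+Q\subseteq gF.\tag{B.4}$$
The Brunn–Minkowski inequality $|P|^{1/n}+|Q|^{1/n}\le|P+Q|^{1/n}$ now gives $x+y\le2z$. In particular, $xy\le z^2$. Subtracting the inequalities in (B.3), we obtain
$$z-1-\log z\le-\frac N{2n}\log(1-\eta^2).$$
Here $N\le33n/\varepsilon^2$, and $-\log(1-\eta^2)\le\eta^2/(1-\eta^2)\le\varepsilon^2/15$. The right side is thus at most $1.1$. The left side increases for $z\ge1$ and exceeds $1.106$ at $z=3.3$. Therefore $g<6.6\,n$.

Next, use (B.3), $y\le2z$, and $s-1-\log s\ge0$ at $s=2z$:
$$u=l+g\ge N\log(1+\eta)+n\big(2z-1-\log(2z)\big)\ge N\log(1+\eta).$$
Since $\eta\le1/4$, we have $\log(1+\eta)\ge7\eta/8$, and so $u\ge7n/\varepsilon$. Consequently $0<g/u<\varepsilon$ and $l>0$.

*Part 5: The inclusions.* Take $a\in P$ and $a'\in Q$. By (5),
$$a+A\subseteq uF,\qquad a'+lF\subseteq A.$$
By (B.4), $a+a'=gc$ for some $c\in F$. Thus $\hat F=(a+A)/u$ satisfies
$$F\supseteq\hat F\supseteq\frac gu\,c+\frac lu\,F=c+\Big(1-\frac gu\Big)(F-c)\supseteq c+(1-\varepsilon)(F-c).$$
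Each round adds one device, so the size is at most $N$. ∎

## Appendix C: Proofs of Propositions 2 and 3

*Proof of Proposition 2.* For every $j\le H<k\le2H$, take an EV that needs one unit and can charge only in periods $j$ and $k$. Its flexibility set is the segment $[e_j,e_k]$. Consider an $\varepsilon$-accurate reduced model of size $N$. Then
$$\omega_F(x)=\sum_{j,k}|x_j-x_k|,\qquad\omega_{\hat F}(x)=\sum_{j,k}w_{jk}|x_j-x_k|,$$
and (3) gives $(1-\varepsilon)\omega_F\le\omega_{\hat F}\le\omega_F$. Taking $x=e_j$ shows that $\sum_kw_{jk}\ge(1-\varepsilon)H$ for each $j$.

Let $\zeta_k$ be independent uniform signs. Choose signs $\xi_j$ so that
$$S:=\sum_j\Big|\sum_kw_{jk}\zeta_k\Big|=\sum_{j,k}w_{jk}\xi_j\zeta_k .$$
Put $m=(\sum_j\xi_j)(\sum_k\zeta_k)$. Since $|\xi_j-\zeta_k|=1-\xi_j\zeta_k$, we have
$$2S=\omega_{\hat F}(-\xi,\zeta)-\omega_{\hat F}(\xi,\zeta)\le(H^2+m)-(1-\varepsilon)(H^2-m)\le\varepsilon H^2+2H\Big|\sum_k\zeta_k\Big| .$$
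Hence $\mathbb ES\le\varepsilon H^2/2+H^{3/2}\le3\varepsilon H^2/2$.

Let $d_j\ge1$ be the number of nonzero weights in row $j$, so that $\sum_jd_j=N$. Khintchine's inequality, Cauchy–Schwarz, and Jensen's inequality give
$$\mathbb ES\ge\sum_j\Big(\tfrac12\sum_kw_{jk}^2\Big)^{1/2}\ge\sum_j\frac{(1-\varepsilon)H}{\sqrt{2d_j}}\ge\frac{H^2}2\sqrt{\frac H{2N}} .$$
Comparing the two bounds yields $N\ge H/(18\varepsilon^2)$. ∎

*Proof of Proposition 3.* Take the fleet $F_j=[e_j,e_{j+H}]$, $j\le H$. The affine hull of $F$ is parallel to $E=\operatorname{span}\{e_j-e_{j+H}:j\le H\}$, which has dimension $H$.

Let a battery be a summand of $\hat F\subseteq F$, and let $V$ be the subspace parallel to its affine hull. Then $V\subseteq E$. The affine hull of a polyhedron is determined by its implicit equalities. By (1), there are therefore index sets $Y$ and $Z$ with
$$V=\Big\{v:\ v_t=0\ (t\in Z),\quad\sum_{s\le t}v_s=0\ (t\in Y)\Big\}.$$
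The set $Y$ cuts the horizon into consecutive blocks. Every $v\in V$ sums to zero on each block, including the last, because $V\subseteq E$.

If two periods $s<t$ outside $Z$ share a block, then $e_s-e_t\in V\subseteq E$. This forces $s\le H$ and $t=s+H$. Thus a block has at most two periods outside $Z$, and a block with two of them contains period $H$. At most one block can do so, and hence $\dim V\le1$.

By (3), $\hat F$ has dimension $H$. It therefore has at least $H$ summands. ∎

## Appendix D: Proof of Theorem 2

Write $h_i=h_{F_i-c_i}\ge0$, $\ h=\sum_ih_i$, and $\omega_i=\omega_{F_i}$. Each $\omega_i$ is a seminorm, and subadditivity gives $|h_i(x)-h_i(y)|\le\omega_i(x-y)$. Let $\mu$ be the law of $X$, and let $\mathcal B=\{x:h(x)\le1\}$. Since $h(X)$ has the Gamma distribution with shape $n$, we have $\mathbb Eh(X)=n$. In particular, $\hat\Lambda\ge n$.

**Lemma 2.** Let $\nu$ be a seminorm with $\mu\{\nu\le M\}\ge1/2$, where $M>0$. A subset of $\mathcal B$ with pairwise $\nu$-distances greater than $r$ has at most $2e^{2M/r}$ points. Moreover, $\nu\le10M$ on $\mathcal B$.

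*Proof.* Put $W=\{\nu\le M\}$. The sets $W+(2M/r)x$, for $x$ in the subset, are disjoint. Subadditivity of $h$ gives $\mu(W+y)\ge e^{-h(y)}\mu(W)$, so each has measure at least $e^{-2M/r}/2$. This proves the first claim. If $x\in\mathcal B$ had $\nu(x)>10M$, the points $0,x/2,x$ would give $3\le2e^{0.4}$, which is false. ∎

Put
$$\varphi_j=\frac{h_{i_j}}{\pi_{i_j}},\qquad\hat h=\frac1N\sum_j\varphi_j,\qquad\mathcal E=\sup_{x\in\mathcal B}|\hat h(x)-h(x)| .$$
Then $\mathbb E\varphi_j=h$. Markov's inequality lets us apply Lemma 2 to $\omega_i$ with $M=2\tau_i$. This gives
$$0\le\varphi_j\le20\hat\Lambda\quad\text{on }\mathcal B.\tag{D.1}$$

*Part 1: Covering numbers.* Fix the sample, and let $\nu=\max_j\omega_{i_j}/\pi_{i_j}$. Borell's lemma [22] states that every nonzero seminorm $\omega$ of a full-dimensional log-concave vector satisfies
$$\Pr\{\omega(X)>t\,\mathbb E\omega(X)\}\le2e^{-c_0t}.$$
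A union bound therefore gives $\mu\{\nu\le M\}\ge1/2$ for $M=C\hat\Lambda\log(2N)$. This $M$ does not depend on the sample.

Let $\mathcal N(r)$ be the covering number of $\mathcal B$ at $\nu$-distance $r$. By Lemma 2, $\mathcal N(r)=1$ for $r\ge10M$. For smaller $r$, Lemma 2 and the usual volume bound give
$$\log\mathcal N(r)\le\min\{9M/r,\ n\log(1+20M/r)\}.$$
Use the first bound for $r\ge M/n$ and the second for $r<M/n$. This yields
$$\int_0^\infty\sqrt{\log\mathcal N(s^2)}\,ds\le C\sqrt M\log(2n).\tag{D.2}$$

*Part 2: Expected error.* Let $\xi_j$ be independent uniform signs, and put $Z_x=N^{-1}\sum_j\xi_j\varphi_j(x)$. Given the sample, $Z_0=0$, and the increments of $Z$ are subgaussian for the metric
$$d(x,y)^2=\frac1{N^2}\sum_j\big(\varphi_j(x)-\varphi_j(y)\big)^2 .$$
Since $\varphi_j\ge0$, all $x,y\in\mathcal B$ satisfy
$$d(x,y)^2\le\frac{\nu(x-y)}N\big(\hat h(x)+\hat h(y)\big)\le\frac{2(1+\mathcal E)}N\,\nu(x-y).$$
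Dudley's entropy bound [23] and (D.2) give
$$\mathbb E_\xi\sup_{\mathcal B}|Z_x|\le C\log(2n)\sqrt{(1+\mathcal E)M/N}.$$
By symmetrization and Jensen's inequality,
$$\mathbb E\,\mathcal E\le\theta\sqrt{1+\mathbb E\,\mathcal E},\qquad\theta=C\log(2n)\sqrt{M/N}.$$
The assumed sample size, with a large enough constant, makes $\theta\le\varepsilon/16$. Hence $\mathbb E\,\mathcal E\le2\theta\le\varepsilon/8$.

*Part 3: Concentration.* By (D.1), each $\varphi_j(x)$ with $x\in\mathcal B$ is bounded by $20\hat\Lambda$ and has variance at most $20\hat\Lambda$. Talagrand's inequality for bounded empirical processes, in Bousquet's form [23], gives with probability at least $1-\rho$
$$\mathcal E\le2\,\mathbb E\,\mathcal E+C\sqrt{\frac{\hat\Lambda\log(1/\rho)}N}+C\,\frac{\hat\Lambda\log(1/\rho)}N\le\frac\varepsilon2 .$$
By homogeneity, $(1-\varepsilon/2)h\le\hat h\le(1+\varepsilon/2)h$ on $\mathbb R^n$. The support function of $\hat F-c$ is $\hat h/(1+\varepsilon/2)$, which lies between $(1-\varepsilon)h$ and $h$. This is (3). ∎

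## Appendix E: Proof of Corollary 1

We use the following comparison from [19]. There are universal constants $C$ and $\alpha'$ with this property. Let $Y$ be an isotropic log-concave vector in $\mathbb R^n$, let $G$ be a standard Gaussian vector, and put $L_n=C\log^{\alpha'}(n+1)$. Every gauge $\psi$, symmetric or not, satisfies
$$L_n^{-1}\,\mathbb E\psi(G)\le\mathbb E\psi(Y)\le L_n\,\mathbb E\psi(G).$$
After a linear change of variables, this holds for every centered full-dimensional log-concave vector and the centered Gaussian with the same covariance.

The function defining $c^*$ tends to infinity at the boundary of $F$, and its gradient at $c$ is $\mathbb EX$. Hence $\mathbb EX=0$ when $c=c^*$. Let $h=h_{F-c^*}$, and let $G$ now be the centered Gaussian with the covariance of $X$. Apply the upper comparison to $x\mapsto h(-x)$ and the lower comparison to $h$. Since $G$ and $-G$ have the same law,
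$$\mathbb Eh(-X)\le L_n\,\mathbb Eh(-G)=L_n\,\mathbb Eh(G)\le L_n^2\,\mathbb Eh(X)=L_n^2\,n .$$
Widths add under Minkowski sums, so
$$\Lambda(c^*)=\mathbb Eh(X)+\mathbb Eh(-X)\le(1+L_n^2)\,n .$$
Theorem 2, with $\hat\tau_i=\tau_i$ and $\rho=1/2$, completes the proof. ∎
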